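\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{E}}
\renewcommand{\P}[1]{\operatorname{P}\left(#1\right)}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\MI}{\operatorname{I}}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\inj}{\mathrm{inj}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}{\noindent{\bf Proof} }{\hfill$\blacksquare$\medskip}

\title{Two-Sided Moment Bounds for Gaussian Chaos in Every Normed Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of a polynomial in independent Gaussian variables whose coefficients lie in an arbitrary normed space. Our main results determine all of its moments, up to constants that depend only on the degree. The answer is given by expectations in which some of the Gaussian vectors are frozen at deterministic unit arrays. This proves a conjecture of Adamczak, Lata{\l}a and Meller for every order, including their conjectured Hanson--Wright inequality in Banach spaces. The main step moves a supremum over a continuum of directions outside an expectation, by approximating the maximizing direction from a noisy observation. We also derive two-sided tail bounds, and work out examples involving matrices and tensors.
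\end{abstract}

\section{Introduction}

Let $A=(a_{i_1\ldots i_d})$ be an $n\times\cdots\times n$ array of vectors in a real normed space $F$, and let $g^1,\ldots,g^d$ be independent standard Gaussian vectors in $\R^n$. The object of this paper is the decoupled {\em Gaussian chaos} of order $d$,
\begin{equation}
\label{eq:S}
S=\sum_{i_1,\ldots,i_d}a_{i_1\ldots i_d}\,g^1_{i_1}\cdots g^d_{i_d}.
\end{equation}
We would like to know its moments $\|S\|_{L_p}=(\E\|S\|^p)^{1/p}$ up to constants that do not depend on $p$, $n$, $A$ or $F$.

There is a natural list of ways in which $S$ can be large. Call a family $\calP$ of disjoint nonempty subsets of $[d]=\{1,\ldots,d\}$ a {\em pattern}. Its members are {\em blocks}, and an element of $[d]$ that lies in no block is {\em free}. The empty pattern is allowed. For each block $I$, take a real array $x^I$ indexed by $i_I=(i_l)_{l\in I}$ with Euclidean norm $\|x^I\|_2\leq1$, and put it in place of the Gaussian vectors of that block:
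\[
A[x]=\sum_{i_1,\ldots,i_d}a_{i_1\ldots i_d}\prod_{I\in\calP}x^I_{i_I}\prod_{l~\text{free}}g^l_{i_l}.
\]
Suprema over $x$ will always range over these unit balls. Define
\begin{equation}
\label{eq:R}
m_\calP(A)=\sup_x\E\|A[x]\|,
\qquad
R_p(A)=\max_\calP\,p^{|\calP|/2}\,m_\calP(A),
\end{equation}
so that $m_\emptyset(A)=\E\|S\|$. Adamczak, Lata{\l}a and Meller showed that $R_p(A)$ bounds $\|S\|_{L_p}$ from below, up to a constant. They conjectured that it also bounds it from above, first for $d=2$ \cite{alm20} and then for all $d$ \cite{alm21}.

We prove this conjecture. Theorem~\ref{th:moments} in Section~\ref{sec:main} says that in every normed space
\begin{equation}
\label{eq:main}
\|S\|_{L_p}~\asymp_d~R_p(A)\qquad\text{for all }p\geq1,
\end{equation}
where $\asymp_d$ denotes equality up to factors depending only on $d$. For a symmetric array $(a_{ij})$ and a single Gaussian vector $g$, Corollary~\ref{cor:poly} turns this into the following estimate for the quadratic form $Q=\sum a_{ij}(g_ig_j-\delta_{ij})$:
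\begin{align}
\|Q\|_{L_p}~\asymp~&\E\|Q\|+\sqrt p\,\sup_{\|x\|_2\leq1}\E\Big\|\sum a_{ij}x_ig_j\Big\|
+\sqrt p\,\sup_{\|X\|_2\leq1}\Big\|\sum a_{ij}X_{ij}\Big\| \nonumber\\
&+p\sup_{\|x\|_2,\|y\|_2\leq1}\Big\|\sum a_{ij}x_iy_j\Big\|.
\label{eq:HW}
\end{align}
Note that \eqref{eq:main} does not evaluate $\E\|S\|$, which is already a delicate quantity when $d=1$. We also make no attempt to optimize the dependence of the constants on $d$.

\subsection{Motivating applications}

\subsubsection{Uniform guarantees for random projections}

Guarantees for a random measurement matrix often come down to a quantity of the form $\sup_{M\in\calT}|\,\|Mg\|_2^2-\E\|Mg\|_2^2\,|$ for a family of matrices $\calT$. This is the case for the restricted isometry constants of random convolutions \cite{kmr14}, and for the distortion of a Gaussian projection on a continuously parameterized collection of subspaces \cite{mr14}. Such a supremum is the norm of a quadratic chaos with values in the bounded functions on $\calT$. Estimate \eqref{eq:HW} identifies its moments for every $\calT$.

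\subsubsection{Random matrices with polynomial entries}

A matrix whose entries are Gaussian polynomials is a polynomial with matrix coefficients, and its spectral norm is covered by Corollary~\ref{cor:poly}. Both this norm and the supremum norm above fall outside the class of spaces for which \eqref{eq:main} was previously established.

\subsection{Suprema over a continuum of directions}
\label{sec:idea}

Repeated use of Gaussian concentration bounds $\|S\|_{L_p}$ in terms of
\begin{equation}
\label{eq:z}
z_\calP(A)=\E\sup_x\|A[x]\|,
\end{equation}
where the supremum is now {\em inside} the expectation. The difficulty in \eqref{eq:main} is to move it outside.

Our plan has a loose parallel in the analysis of compressed subspace matching by Mantzel and Romberg \cite{mr14}. To control a norm-valued process over a continuum, they replace the index by nearby members of finite approximations and apply a tail bound at each of them. The price is a shift of the deviation parameter by a constant $\Delta$, which measures the logarithmic size of the approximations. In this way they show that a least-squares match to a Gaussian observation is accurate when $\Delta$ is small.

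Our index set is the unit ball of $\R^n$, whose nets have logarithmic size of order $n$. We therefore approximate only the random vector at which the supremum is attained. We observe this vector in Gaussian noise and replace it by its conditional mean. The mutual information of the observation then plays the role of $\Delta$, and the noise level can be set so that it is at most $p$. It remains to show that the approximation is accurate. A least-squares match does this if we are also given a noisy copy of the Gaussian vector that drives the process. Because entropy contracts under Gaussian noise, withholding that copy at most doubles the mutual information.

\subsection{Related work}

For $F=\R$, the upper bound for quadratic forms is due to Hanson and Wright \cite{hw71}, and \eqref{eq:main} for all $d$ is a theorem of Lata{\l}a \cite{latala06}. Other proofs of it were given by Lehec \cite{lehec11} and Aden-Ali \cite{adenali25}, and Adamczak and Wolff \cite{aw15} treated general real polynomials. For general $F$, two-sided bounds in terms of the quantities \eqref{eq:z} go back to Borell \cite{borell84} and Arcones and Gin\'e \cite{ag93}.

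The closest results are in \cite{alm20,alm21}. The first paper proves \eqref{eq:HW} up to factors of $\log(ep)$. It also proves it without those factors when a term $\E\|\sum a_{ij}g_{ij}\|$, involving an array of independent Gaussians, is added. The second paper gives an upper bound of every order with extra terms of the same kind. This yields \eqref{eq:main} in spaces that satisfy
\begin{equation}
\label{eq:alpha}
\E\Big\|\sum a_{ij}g_{ij}\Big\|\leq K\,\E\Big\|\sum a_{ij}g^1_ig^2_j\Big\|\qquad\text{for all }(a_{ij}),
\end{equation}
such as $L_q$ with $q<\infty$, with constants depending on $K$. To our knowledge these were the best general results, and the conjecture was open for every $d\geq2$.

Several of our ingredients are borrowed. Mutual information replaces the union bound in \cite{rz16}, and is combined with chaining in \cite{aav18}. Decomposing a distribution by conditioning on a Gaussian observation is the view of stochastic localization taken in \cite{em22}. The relation between estimation error and Gaussian width is well known; see \cite{chatterjee14,zadik26}. The new steps are the use of entropy contraction in Theorem~\ref{th:select} and the induction over patterns in Theorem~\ref{th:exchange}.

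\section{Main results}
\label{sec:main}

Throughout, $C_d$ denotes a constant depending only on $d$, whose value may change from line to line. We write $R_p^*(A)$ for the maximum in \eqref{eq:R} taken over nonempty patterns only. For $J\subset[d]$, we write $z_J$ for $z_\calP$ when $\calP$ consists of the singletons of $J$. The starting point is the classical reduction \cite{borell84,ag93}, whose short proof is recalled in the appendix.

\begin{lemma}
\label{lm:borell}
For all $p\geq1$,
\[
\big\|\,\|S\|-\E\|S\|\,\big\|_{L_p}\leq C_d\sum_{\emptyset\neq J\subset[d]}p^{|J|/2}z_J(A).
\]
\end{lemma}

Our first main result replaces the $z_J$ by the $m_\calP$. It includes a concentration inequality that is stronger than the conjectured upper bound.

\begin{theorem}
\label{th:moments}
For every real normed space $F$, every array $A$ of order $d$ with values in $F$, and every $p\geq1$,
\[
C_d^{-1}R_p(A)~\leq~\|S\|_{L_p}~\leq~C_d\,R_p(A).
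\]
Moreover, for every $\lambda\geq1$,
\begin{equation}
\label{eq:conc}
\big\|\,\|S\|-\E\|S\|\,\big\|_{L_p}~\leq~C_d\left(\lambda^{-1}\E\|S\|+\lambda^{d-1}R_p^*(A)\right).
\end{equation}
\end{theorem}

The theorem determines the tails of $S$, and it extends to polynomials that are neither decoupled nor homogeneous.

\begin{corollary}
\label{cor:tail}
Let $A\neq0$, $t>0$ and $\eta=\min_{\calP\neq\emptyset}(t/m_\calP(A))^{2/|\calP|}$. Then
\[
\P{\|S\|>C_d(\E\|S\|+t)}\leq e^{1-\eta},
\qquad
\P{\|S\|\geq C_d^{-1}(\E\|S\|+t)}\geq e^{-C_d(1+\eta)}.
\]
\end{corollary}

\begin{corollary}
\label{cor:poly}
Let $f:\R^n\to F$ be a polynomial of degree at most $d$, let $g$ be a standard Gaussian vector, and let $A_k=\E\nabla^kf(g)$. Then for all $p\geq1$,
\[
\|f(g)\|_{L_p}~\asymp_d~\E\|f(g)\|+\sum_{k=1}^dR_p^*(A_k).
\]
\end{corollary}

For the quadratic form $Q$ we have $A_1=0$ and $A_2=2(a_{ij})$, which gives \eqref{eq:HW}.

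The next result carries out the plan of Section~\ref{sec:idea} for one Gaussian vector and one supremum. Here $\|\cdot\|_2$ applied to a matrix is the Frobenius norm.

\begin{theorem}
\label{th:select}
Let $\calT$ be a finite set of real matrices of the same size, and let $g,g'$ be independent standard Gaussian vectors. Let $T=T(g)$ be any measurable function of $g$ with values in $\calT$. Set
\begin{align*}
\alpha&=\sup_{\|x\|_2\leq1}\E\max_{M\in\calT}\<Mg,x\>,
&\beta&=\max_{M\in\calT}\|M\|_\op,\\
W&=\E\max_{M\in\calT}\<Mg,g'\>,
&H&=\left(\E\|T\|_2^2\right)^{1/2}.
\end{align*}
Then for every $q>0$,
\[
\left(\E\|Tg\|_2^2\right)^{1/2}~\leq~\alpha+\sqrt q\,\beta+5H+\frac{46\,W}{\sqrt q}.
\]
\end{theorem}

Choosing $T$ to maximize $\|Mg\|_2$ and taking $q=p$ settles the case $d=2$. For higher orders it matters that $H$ is an average for the selected matrix, rather than a maximum over $\calT$. This lets us handle blocks of any size, and leads to our last main result.

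\begin{theorem}
\label{th:exchange}
For every array $A$ of order $d$ with values in a real normed space, every pattern $\calP$, and every $p\geq1$,
\[
p^{|\calP|/2}z_\calP(A)~\leq~C_d\,R_p(A).
\]
\end{theorem}

\section{Examples of coefficient spaces}

We now compute the bounds in three settings.

\subsection{Real coefficients}

If $F=\R$, then $\E|A[x]|$ is comparable to the Euclidean norm of the coefficients of $A[x]$, by Lemma~\ref{lm:khintchine} and the Cauchy--Schwarz inequality. Hence $m_\calP(A)\asymp_d m_{\calP'}(A)$, where $\calP'$ is obtained by gathering the free indices, if any, into one more block. Only partitions of $[d]$ then matter in \eqref{eq:R}, and Theorem~\ref{th:moments} reduces to the theorem of \cite{latala06}.

\subsection{The trace norm}

Let $F$ be the $n\times n$ matrices with the trace norm, and let $a_{ij}=e_ie_j^{\mathrm T}$. Then $m_\emptyset\asymp n$, the three patterns with one block have $m_\calP\asymp\sqrt n$, and the pattern with two blocks has $m_\calP=1$. So $R_p\asymp n+p$, which is indeed the size of the moments of $\|S\|=\|g^1\|_2\|g^2\|_2$.

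The left side of \eqref{eq:alpha} is of order $n^{3/2}$ here, so the extra terms in the earlier bounds can lose a power of the dimension. Every finite-dimensional normed space embeds almost isometrically in some $\ell_\infty^N$. It follows that \eqref{eq:alpha} also fails, with any fixed $K$, for supremum norms and spectral norms.

\subsection{Sums of third-order tensors}

Let $T_1,\ldots,T_n$ be trilinear forms on $\R^N$. Write $\|T_i\|_\inj$ for the maximum of $T_i$ over triples of unit vectors, and set $\sigma^2=\sum_i\|T_i\|_\inj^2$. Consider the matrices $u\mapsto\sum_iu_iT_i(\cdot,y,z)$ with $y,z$ unit vectors. For any finite set of them, $\beta\leq\sigma$ and $H\leq\sigma$.

For $N\times N$ matrices $B_i$ we have $\E\|\sum g_iB_i\|_\op\leq(2\log(2N)\sum\|B_i\|_\op^2)^{1/2}$ by \cite[Thm.\ 4.1.1]{tropp15}. This gives $\alpha\leq\sigma\sqrt{2\log 2N}$ and, after conditioning on $g'$, $W\leq\sigma\sqrt{2N\log 2N}$. We apply Theorem~\ref{th:select} with $q=\sqrt{N\log2N}$ and let the finite set become dense, obtaining
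\[
\E\Big\|\sum_ig_iT_i\Big\|_\inj\leq C\,(N\log2N)^{1/4}\,\sigma.
\]
The general bound of \cite{bgjlr24} has exponent $1/3$ in this case. The conjectured factor is polylogarithmic, and we do not reach it.

\section{Technical details}

The coefficients of an array span a finite-dimensional space, so all the suprema below are measurable and have finite moments. We write $\gamma$ for the standard Gaussian measure.

\subsection{Proof of Theorem~\ref{th:moments} and its corollaries}

We use Theorem~\ref{th:exchange}, which is proved independently below, with $q=\lambda^2p$ in place of $p$. For $J\neq\emptyset$,
\[
p^{|J|/2}z_J(A)\leq\lambda^{-1}q^{|J|/2}z_J(A)\leq C_d\,\lambda^{-1}\max\left(\E\|S\|,~\lambda^dR_p^*(A)\right).
\]
Lemma~\ref{lm:borell} now gives \eqref{eq:conc}, and $\lambda=1$ gives the upper bound.

The lower bound is from \cite{alm21}; we include a proof. Fix a block $I$ and $x^I$ in its unit ball. For a real array $u$ indexed by $i_I$, let $\rho(u)$ be the $L_p$ norm of the chaos obtained from \eqref{eq:S} by substituting $u$ for $\bigotimes_{l\in I}g^l$. This is a seminorm. By the Hahn--Banach theorem there is an array $c$ with $|\<c,u\>|\leq\rho(u)$ for all $u$ and $\<c,x^I\>=\rho(x^I)$, so $\|c\|_2\geq\rho(x^I)$.

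Given all but one of the vectors $g^l$ with $l\in I$, the variable $\<c,\bigotimes_{l\in I}g^l\>$ is a centered Gaussian. Lemma~\ref{lm:khintchine} bounds the mean of its standard deviation from below, and so
\[
\|S\|_{L_p}\geq\Big\|\Big\<c,\bigotimes_{l\in I}g^l\Big\>\Big\|_{L_p}\geq C_d^{-1}\sqrt p\,\|c\|_2\geq C_d^{-1}\sqrt p\,\rho(x^I).
\]
Repeating this for each block of $\calP$ gives $\|S\|_{L_p}\geq C_d^{-1}p^{|\calP|/2}\E\|A[x]\|$. This completes the proof of the theorem.

For Corollary~\ref{cor:tail}, take $p=\max(1,\eta)$. Then $R_p\geq\max(\E\|S\|,t)$, with equality if $\eta\geq1$. The first bound is trivial for $\eta<1$, and is Markov's inequality otherwise. For the second, $R_{2p}\leq2^{d/2}R_p$, so the Paley--Zygmund inequality gives
\[
\P{\|S\|\geq\tfrac12\|S\|_{L_p}}\geq\tfrac14\left(\|S\|_{L_p}/\|S\|_{L_{2p}}\right)^{2p}\geq e^{-C_dp}.
\]

Corollary~\ref{cor:poly} follows from Theorem~\ref{th:moments} and the next lemma, applied once with exponent $p$ and once with exponent $1$. The lemma is standard \cite{ag93,alm21} and is proved in the appendix.

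\begin{lemma}
\label{lm:decouple}
In the setting of Corollary~\ref{cor:poly}, let $S_k$ be the decoupled chaos with array $A_k$. Then $\|f(g)\|_{L_p}\asymp_d\|\E f(g)\|+\sum_{k=1}^d\|S_k\|_{L_p}$ for all $p\geq1$.
\end{lemma}

\subsection{Proof of Theorem~\ref{th:select}}

Set $v=Tg$ and $Z^2=\E\|v\|_2^2$. We may assume that $Z>0$. Let $\xi$ be a standard Gaussian vector independent of $g$, and define the observations
\[
y_s=\sqrt s\,v+\xi,\qquad s>0.
\]
We work at $t=q/Z^2$, with the approximation $\bar v=\E[v\mid y_t]$. Then
\begin{equation}
\label{eq:split}
Z^2=\E\|\bar v\|_2^2+\mmse(t),\qquad\text{where}\quad\mmse(t)=\E\|v-\bar v\|_2^2.
\end{equation}
Let $\Delta=\MI(g;y_t)$ be the mutual information between $g$ and the observation. Since $y_t$ depends on $g$ only through $v$, we also have $\Delta=\MI(v;y_t)$. Proposition~\ref{prop:immse} gives
\begin{equation}
\label{eq:Delta}
\frac t2\,\mmse(t)~\leq~\Delta~\leq~\frac t2\,Z^2=\frac q2.
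\end{equation}
We bound the two terms of \eqref{eq:split} in turn.

\paragraph{The approximation.}
For fixed $x$, the function $\phi_x(u)=\max_{M\in\calT}\<Mu,x\>$ is $\beta\|x\|_2$-Lipschitz, and its Gaussian mean is at most $\alpha\|x\|_2$. Let $\nu_y$ be the law of $g$ given $y_t=y$, so that $\E\KL(\nu_{y_t}\|\gamma)=\Delta$. The vector $\bar v$ is a function of $y_t$, so Proposition~\ref{prop:lip} gives
\[
\|\bar v\|_2^2=\E[\<Tg,\bar v\>\mid y_t]\leq\E[\phi_{\bar v}(g)\mid y_t]\leq\|\bar v\|_2\left(\alpha+\beta\sqrt{2\KL(\nu_{y_t}\|\gamma)}\right).
\]
Divide by $\|\bar v\|_2$ where it is nonzero, take $L_2$ norms, and use \eqref{eq:Delta}. The result is
\begin{equation}
\label{eq:head}
\left(\E\|\bar v\|_2^2\right)^{1/2}\leq\alpha+\beta\sqrt{2\Delta}\leq\alpha+\sqrt q\,\beta.
\end{equation}

\paragraph{The error.}
Let $h$ be a copy of $g$ independent of $(g,\xi)$, and set $\tilde g=(g+h)/\sqrt2$. The law of $\tilde g$ given $y_t=y$ is obtained from $\nu_y$ by the noise operation of Proposition~\ref{prop:sdpi} with $r^2=1/2$. Averaging that proposition over $y$ gives $\MI(\tilde g;y_t)\leq\Delta/2$.

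Given $g$, the vectors $y_t$ and $\tilde g$ are independent. The chain rule therefore gives
\[
\Delta=\MI((g,\tilde g);y_t)=\MI(\tilde g;y_t)+\MI(g;y_t\mid\tilde g).
\]
The last term equals $\MI(v;y_t\mid\tilde g)$. Since $\Delta$ is finite, we can rearrange and apply Proposition~\ref{prop:immse} conditionally on $\tilde g$:
\begin{equation}
\label{eq:side}
\Delta~\leq~2\,\MI(v;y_t\mid\tilde g)~=~\int_0^t\E\big\|v-\E[v\mid y_s,\tilde g]\big\|_2^2\,ds.
\end{equation}

We bound the integrand by exhibiting an estimator. The finite set $\mathcal K=\{\sqrt2\,M\tilde g:M\in\calT\}$ is determined by $\tilde g$, and it contains
\[
u=\sqrt2\,T\tilde g=v+Th.
\]
Because $h$ is independent of $T$, we have $\E\|Th\|_2^2=H^2$. Let $\hat u$ be the least-squares match, that is, a point of $\mathcal K$ closest to $y_s/\sqrt s=u-Th+\xi/\sqrt s$. Comparing $\hat u$ with $u$ gives
\[
\|\hat u-u\|_2^2\leq2\Big\<\hat u-u,\frac{\xi}{\sqrt s}-Th\Big\>
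\leq\frac12\|\hat u-u\|_2^2+2\|Th\|_2^2+\frac2{\sqrt s}\<\hat u-u,\xi\>.
\]
Now $\E\<u,\xi\>=0$. Also $\E\<\hat u,\xi\>\leq\sqrt2\,W$, since $\tilde g$ and $\xi$ are independent standard Gaussian vectors. Thus $\E\|\hat u-u\|_2^2\leq4H^2+4\sqrt2\,W/\sqrt s$, and
\[
\E\|\hat u-v\|_2^2\leq2\E\|\hat u-u\|_2^2+2H^2\leq10H^2+\frac{8\sqrt2\,W}{\sqrt s}.
\]
As $\hat u$ is a function of $(y_s,\tilde g)$, this bounds the integrand in \eqref{eq:side}. Hence $\Delta\leq10tH^2+16\sqrt{2t}\,W$, and \eqref{eq:Delta} yields
\begin{equation}
\label{eq:error}
\mmse(t)\leq20H^2+\frac{32\sqrt2\,W}{\sqrt t}\leq20H^2+\frac{46\,W}{\sqrt q}\,Z.
\end{equation}

Combining \eqref{eq:split}, \eqref{eq:head} and \eqref{eq:error}, we have $Z^2\leq a^2+bZ$ with $a=\alpha+\sqrt q\,\beta+5H$ and $b=46W/\sqrt q$. This implies $Z\leq a+b$, which is the theorem.

\subsection{Proof of Theorem~\ref{th:exchange}}

We first extend Theorem~\ref{th:select} from a single index to a block. Arrays may be indexed by any subset of $[d]$, and their patterns are then patterns of that subset.

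\begin{lemma}
\label{lm:block}
Let $i\in I$ and $j\notin I$, and let $B$ be an array indexed by $I\cup\{j\}$ with values in a normed space. Write $w=(g^l)_{l\in I\setminus\{i\}}$ and
\[
Y(B)=\E_w\sup_{x^{\{i\}}}\E_{g^j}\big\|B[x^{\{i\}}]\big\|.
\]
Then for every $q>0$,
\[
(2/\pi)^{(|I|-1)/2}\,z_{\{I\}}(B)\leq\frac{46}{\sqrt q}\,z_\emptyset(B)+5\,z_{\{I\cup\{j\}\}}(B)+\sqrt q\,z_{\{\{i\},\{j\}\}}(B)+Y(B).
\]
\end{lemma}

\begin{proof}
Applying a functional of norm at most one to the entries of $B$ produces a real array $\tau$. These arrays form a compact set, and each has $\|\tau\|_2\leq z_{\{I\cup\{j\}\}}(B)$. Write $\tau(g^j)$ for the array indexed by $I$ obtained by contracting position $j$ with $g^j$. By duality,
\[
z_{\{I\}}(B)=\E\sup_\tau\|\tau(g^j)\|_2.
\]
By monotone convergence, it suffices to bound this expectation with $\tau$ restricted to a finite subset. Let $\tau^*$ be the maximizer in that subset, with ties broken in a fixed order. It is a function of $g^j$ and does not depend on $w$.

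For fixed $w$, contracting the positions $I\setminus\{i\}$ with $w$ turns each $\tau$ into a matrix $\tau_w$ that maps position $j$ to position $i$. Apply Theorem~\ref{th:select} to these matrices with $g=g^j$, $g'=g^i$ and $T=\tau^*_w$, and then average over $w$.

By Lemma~\ref{lm:khintchine}, the left side has average at least
\[
\E\|\tau^*_wg^j\|_2\geq(2/\pi)^{(|I|-1)/2}\E\|\tau^*(g^j)\|_2.
\]
On the right, the definitions give
\[
\E_w\alpha\leq Y(B),\qquad\E_w\beta\leq z_{\{\{i\},\{j\}\}}(B),\qquad\E_wW\leq z_\emptyset(B).
\]
Finally, since $\tau^*$ is independent of $w$,
\[
\E_wH\leq\left(\E\|\tau_w^*\|_2^2\right)^{1/2}=\left(\E\|\tau^*\|_2^2\right)^{1/2}\leq z_{\{I\cup\{j\}\}}(B).
\]
\end{proof}

We prove Theorem~\ref{th:exchange} by induction on $d$, for all normed spaces and all $p\geq1$ at once. Fix $A$ and $p$, and abbreviate
\[
R=R_p(A),\qquad\zeta(\calP)=p^{|\calP|/2}z_\calP(A).
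\]
If $\calP$ is empty or has no free index, then $z_\calP=m_\calP$ and so $\zeta(\calP)\leq R$. This settles $d=1$. Let $d\geq2$, and assume the theorem for all smaller orders.

\paragraph{A recursion between patterns.}
Suppose that $\calP$ has a block $I$ and a free index $j$. Pick $i\in I$, and define
\[
\calP_0=\calP\setminus\{I\},\qquad
\calP_1=\calP_0\cup\{I\cup\{j\}\},\qquad
\calP_2=\calP_0\cup\{\{i\},\{j\}\}.
\]
We claim that for every $\lambda\geq1$,
\begin{equation}
\label{eq:rec}
\zeta(\calP)\leq C_d\left(\lambda^{-1}\zeta(\calP_0)+\zeta(\calP_1)+\lambda\,\zeta(\calP_2)+\lambda^dR\right).
\end{equation}

Let $D$ be the set of free indices of $\calP_0$. Let $F_0$ be the space of $F$-valued multilinear maps of the arrays $(x^{I'})_{I'\in\calP_0}$, normed by the supremum over their unit balls. (If $\calP_0$ is empty, $F_0=F$.) We can regard $A$ as an array $A_0$ indexed by $D$ with values in $F_0$. Then $z_\calQ(A_0)=z_{\calP_0\cup\calQ}(A)$ for every pattern $\calQ$ of $D$.

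Contract the positions $D\setminus(I\cup\{j\})$ of $A_0$ with their Gaussian vectors, and call the result $B$. Apply Lemma~\ref{lm:block} to $B$ with $q=\lambda^2p$, take expectations, and multiply by $p^{|\calP|/2}$. The patterns $\calP_0,\calP_1,\calP_2$ have $|\calP|-1$, $|\calP|$ and $|\calP|+1$ blocks, so we obtain
\begin{equation}
\label{eq:rec0}
\zeta(\calP)\leq C_d\left(\lambda^{-1}\zeta(\calP_0)+\zeta(\calP_1)+\lambda\,\zeta(\calP_2)+p^{|\calP|/2}\E Y(B)\right).
\end{equation}

To bound the last term, we absorb $g^j$ into the norm. Contracting position $j$ of $A_0$ with $g^j$ gives an array $A_1$ indexed by $D\setminus\{j\}$, which we regard as deterministic with values in $L_1(\gamma;F_0)$. Its order is less than $d$, and $\E Y(B)=z_{\{\{i\}\}}(A_1)$. The induction hypothesis, with $q$ in place of $p$, gives
\begin{equation}
\label{eq:Y}
p^{|\calP|/2}\E Y(B)=\lambda^{-1}p^{|\calP_0|/2}\sqrt q\,\E Y(B)
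\leq C_d\,\lambda^{-1}\max_\calQ\,q^{|\calQ|/2}p^{|\calP_0|/2}m_\calQ(A_1),
\end{equation}
where $\calQ$ ranges over the patterns of $D\setminus\{j\}$.

For $\calQ=\emptyset$, the quantity being maximized is $\zeta(\calP_0)$. For $\calQ\neq\emptyset$, let $A^x$ be the $F$-valued array obtained by contracting the blocks of $\calQ$ in $A$ with $x=(x^{I'})_{I'\in\calQ}$. Then $m_\calQ(A_1)=\sup_xz_{\calP_0}(A^x)$. The order of $A^x$ is less than $d$, and $m_{\calP'}(A^x)\leq m_{\calP'\cup\calQ}(A)$ for each of its patterns $\calP'$. A second use of the induction hypothesis gives
\[
p^{|\calP_0|/2}z_{\calP_0}(A^x)\leq C_d\,R_p(A^x)\leq C_d\,p^{-|\calQ|/2}R.
\]
The quantity being maximized in \eqref{eq:Y} is therefore at most $C_d\lambda^dR$ when $\calQ\neq\emptyset$. Substituting into \eqref{eq:rec0} proves \eqref{eq:rec}.

\paragraph{Solving the recursion.}
Let $b_k$ be the largest value of $\zeta(\calP)$ over patterns with $k$ blocks. These numbers are finite, and $b_0,b_d\leq R$.

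The pattern $\calP_1$ has as many blocks as $\calP$ and one fewer free index. After at most $d$ applications of \eqref{eq:rec}, we reach a pattern with no free index, for which $\zeta\leq R$. Hence there is $L\geq1$, depending only on $d$, such that
\begin{equation}
\label{eq:b}
b_k\leq L\left(\lambda^{-1}b_{k-1}+\lambda\,b_{k+1}+\lambda^dR\right)\qquad\text{for }1\leq k\leq d-1\text{ and all }\lambda\geq1.
\end{equation}

We show by downward induction on $k=d,\ldots,1$ that for every $\epsilon\in(0,1]$ there is a constant $C(d,\epsilon)$ with
\begin{equation}
\label{eq:down}
b_k\leq\epsilon\,b_{k-1}+C(d,\epsilon)\,R.
\end{equation}
This is clear for $k=d$. For $k<d$, take $\lambda=2L/\epsilon$ in \eqref{eq:b}, and bound $b_{k+1}$ using \eqref{eq:down} with $1/(2L\lambda)$ in place of $\epsilon$. We get
\[
b_k\leq\frac\epsilon2\,b_{k-1}+\frac12\,b_k+C'(d,\epsilon)\,R,
\]
which rearranges to \eqref{eq:down}. Finally, take $\epsilon=1$ and start from $b_0\leq R$. This gives $b_k\leq C_dR$ for every $k$, and completes the proof.

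\section{Probability Tools}

The first two facts are standard consequences of the Gaussian logarithmic Sobolev inequality. We write $\KL$ for relative entropy, with natural logarithms.

\begin{proposition}[{\cite[Chs.\ 4 and 5]{blm13}}]
\label{prop:lip}
Let $\phi$ be $L$-Lipschitz on $\R^n$. Then $\|\phi(g)-\E\phi(g)\|_{L_p}\leq CL\sqrt p$ for $p\geq1$, where $C$ is universal. For every probability measure $\nu$ with $\KL(\nu\|\gamma)<\infty$,
\[
\int\phi\,d\nu\leq\int\phi\,d\gamma+L\sqrt{2\KL(\nu\|\gamma)}.
\]
\end{proposition}

\begin{proposition}[{\cite[Thm.\ 5.2.1]{bgl14}}]
\label{prop:sdpi}
Let $X$ have law $\nu$ on $\R^n$, let $h$ be an independent standard Gaussian vector, and let $0\leq r\leq1$. The law $\nu_r$ of $rX+\sqrt{1-r^2}\,h$ satisfies $\KL(\nu_r\|\gamma)\leq r^2\KL(\nu\|\gamma)$.
\end{proposition}

The next identity links information to estimation error.

\begin{proposition}[\cite{gsv05}]
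\label{prop:immse}
Let $v$ be a random vector with $\E\|v\|_2^2<\infty$, and let $y_s=\sqrt s\,v+\xi$ with $\xi$ an independent standard Gaussian vector. Then $\mmse(s)=\E\|v-\E[v\mid y_s]\|_2^2$ is nonincreasing in $s$, and
\[
\MI(v;y_t)=\frac12\int_0^t\mmse(s)\,ds.
\]
\end{proposition}

We also used a Khintchine inequality for arrays.

\begin{lemma}
\label{lm:khintchine}
Let $c$ be a real array, and let $c'$ be obtained by contracting $k$ of its positions with independent standard Gaussian vectors. Then $\E\|c'\|_2\geq(2/\pi)^{k/2}\|c\|_2$.
\end{lemma}

\begin{proof}
For a matrix $M$ with singular values $s_l$, the variable $\|Mg\|_2$ has the same law as the norm of the vector $(s_l|g_l|)_l$. Jensen's inequality gives $\E\|Mg\|_2\geq\sqrt{2/\pi}\,\|M\|_2$. Apply this once for each position.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lm:borell}}

We use induction on $d$; there is nothing to prove for $d=0$. Given $g^1,\ldots,g^{d-1}$, the norm $\|S\|$ is a Lipschitz function of $g^d$ with constant $L=\sup_{x^{\{d\}}}\|A[x^{\{d\}}]\|$. By Proposition~\ref{prop:lip},
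\[
\big\|\,\|S\|-\E\|S\|\,\big\|_{L_p}\leq C\sqrt p\left(\E L+\|L-\E L\|_{L_p}\right)+\big\|\E_{g^d}\|S\|-\E\|S\|\,\big\|_{L_p}.
\]
Here $\E L=z_{\{d\}}(A)$. The variable $L$ is the norm of a chaos of order $d-1$ with values in the operators from $\R^n$ to $F$, and its parameter for $J\subset[d-1]$ is $z_{J\cup\{d\}}(A)$. The variable $\E_{g^d}\|S\|$ is the norm of a chaos of order $d-1$ with values in $L_1(\gamma;F)$, and its parameter for $J$ is at most $z_J(A)$. Applying the induction hypothesis to both proves the lemma.

\section{Proof of Lemma~\ref{lm:decouple}}

Write $f=\sum_{k=0}^df_k$ for the Hermite expansion. Then $f_0=\E f(g)$, and $k!\,f_k$ is the contraction of the symmetric array $A_k$ with the $k$th Wick power of the argument. The operators $U_rf(x)=\E f(rx+\sqrt{1-r^2}\,h)$ are contractions on $L_p(\gamma;F)$, and $U_rf=\sum_kr^kf_k$. Inverting a Vandermonde system expresses each $f_k$ as a fixed linear combination of $d+1$ of the functions $U_rf$. Hence $\|f(g)\|_{L_p}\asymp_d\sum_k\|f_k(g)\|_{L_p}$.

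For $k\geq1$, realize $g$ as $(g^1+\cdots+g^k)/\sqrt k$, and let $\varepsilon_l$ be independent random signs. Wick's formula and polarization give, respectively,
\[
\E[S_k\mid g]=k!\,k^{-k/2}f_k(g),
\qquad
S_k=k^{k/2}\,\E_\varepsilon\Big[\varepsilon_1\cdots\varepsilon_k\,f_k\Big(k^{-1/2}\sum_l\varepsilon_lg^l\Big)\Big].
\]
By Jensen's inequality, $\|f_k(g)\|_{L_p}\asymp_d\|S_k\|_{L_p}$.

\end{document}
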